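\documentclass[11pt]{article}

\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=1.05in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{enumitem}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\newcommand{\ii}{\mathrm i}
\newcommand{\eps}{\varepsilon}
\newcommand{\calB}{\mathcal B}
\newcommand{\calD}{\mathcal D}
\newcommand{\calH}{\mathcal H}
\newcommand{\calL}{\mathcal L}
\newcommand{\calN}{\mathcal N}
\newcommand{\calP}{\mathcal P}
\newcommand{\calQ}{\mathcal Q}
\newcommand{\calR}{\mathcal R}
\newcommand{\calS}{\mathcal S}
\newcommand{\calT}{\mathcal T}
\newcommand{\calV}{\mathcal V}
\newcommand{\id}{\operatorname{id}}
\newcommand{\diver}{\operatorname{div}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
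\newtheorem{lemma}[theorem]{Lemma}

\title{Shears, Stopping Points, and the\\ Analytic Positive Entropy Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove Herman's positive entropy conjecture in the real-analytic category.
There are analytic area-preserving diffeomorphisms of the closed disk that
have positive metric entropy and are arbitrarily close to the identity on any
prescribed complex ball. On every closed oriented analytic surface the same
holds on some fixed complex neighborhood.

We first approximate a nonuniformly hyperbolic map of an annulus by a word in
vertical shears and linearly modulated rotational shears, using DeTurck's
degree-raising mechanism. The word is then realized as a return map along a
loop, each rotational shear being produced by a stopping point of a
Hamiltonian flow. A Newton iteration, whose corrections have poles outside the
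prescribed complex domain, makes the two boundary circles of the annulus
exactly invariant.
\end{abstract}

\section{Introduction}

Rotating each parallel of a sphere through an angle proportional to its height
gives, in cylindrical coordinates, the linear shear
$$
  T_a(s,Y)=(s+aY,Y),\qquad (s,Y)\in\R/\Z\times\R .
$$
DeTurck \cite{DeT} showed that these shears and the rotations generate a dense
group of area-preserving diffeomorphisms. The reason is that the Poisson
bracket with $Y^2/2$ raises degrees one step at a time. We apply this mechanism
to a problem in conservative dynamics.

Herman \cite{Her} conjectured that the identity of the disk is a $C^\infty$
limit of area-preserving diffeomorphisms with positive metric entropy. Berger
and Turaev \cite{BT1} proved this, using perturbations with small support. Such
perturbations are not available for the analytic counterpart of the conjecture,
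put forward in \cite{Ber1}, which to our knowledge has remained open. Here we
prove it. Metric entropy always refers to the normalized area.

\begin{theorem}\label{thm:main}
\leavevmode
\begin{enumerate}[label=\textup{(\alph*)}]
\item For every $\rho>1$ and $\eps>0$ there is an area-preserving
diffeomorphism $f$ of the closed unit disk, with positive metric entropy, that
extends holomorphically to the ball of radius $\rho$ in $\C^2$ and satisfies
$|f-\id|<\eps$ there.
\item Let $M$ be a closed real-analytic surface with an analytic area form.
There is a sequence of Hamiltonian diffeomorphisms of $M$, with positive metric
entropy, that extend holomorphically to a fixed complex neighborhood of $M$ and
converge there uniformly to the identity.
\end{enumerate}
\end{theorem}

The proof separates a model from its realization. Let $\A=\R/\Z\times[0,1]$, and
let $\calP$ be the real span of the functions $Y^l\cos2\pi ms$ and
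$Y^l\sin2\pi ms$. The flow $\varphi_Q^t$ of a Hamiltonian $Q$ is given by
$\dot s=Q_Y$, $\dot Y=-Q_s$. For $\sigma>0$ put
$$
  \ell_j=\{(s,j):s\in\C,\ |\Im s|\le\sigma+3\},\qquad j=0,1 .
$$
A \emph{$\sigma$-model} is a family
$$
  F_p=\varphi_{Q_m}^{t_m(p)}\circ\cdots\circ\varphi_{Q_1}^{t_1(p)},
$$
where $p$ ranges over a closed Euclidean ball, the $t_i$ are continuous and
real, and the $Q_i\in\calP$ are constant on each boundary circle of $\A$. We
require that the complex trajectories defining $F_p$ on $\ell_0\cup\ell_1$ exist
and end in $\{|\Im s|\le\sigma+4\}$.

\begin{proposition}\label{prop:model}
For every $\sigma>0$ there are a $\sigma$-model $F_p$ and $\eta_0>0$ with the
following property. Every continuous family $F'_p$ of smooth area-preserving
diffeomorphisms of $\A$ with $\|F'_p-F_p\|_{C^2}<\eta_0$ has a member whose
upper Lyapunov exponent is positive almost everywhere.
\end{proposition}

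Call a diffeomorphism $F$ of $\A$ a \emph{return map} of $f:M\to M$ if there are
an immersion $\Pi:[-L,L]\times[0,1]\to M$ and an integer $N>L+1$ such that, for
a lift of $F$,
\begin{equation}\label{eq:return}
  \Pi(s+1,Y)=f(\Pi(s,Y)),
  \qquad
  \Pi\circ F=f^N\circ\Pi\quad\text{on }[0,1]^2 .
\end{equation}

\begin{proposition}\label{prop:realize}
Let $M$ be a closed round disk or a closed analytic surface with an analytic area
form. There are a compact complex neighborhood $W$ of $M$ and constants
$w_0,C_0>0$ such that the following holds for all small $\eps>0$. Let $F_p$ be a
$\sigma$-model with $\sigma=w_0/\eps$, and let $\eta_0>0$. Then there are real
Hamiltonians $\calH_p$, continuous and $1$-periodic in time, such that:
\begin{enumerate}[label=\textup{(\alph*)}]
\item $\calH_p$ is holomorphic on $W$, bounded there by $C_0\eps$, and zero on
$\partial M$;
\item the time-one maps of the $\calH_p$ have analytic area-preserving return
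maps $F'_p$, continuous in $p$, with $\|F'_p-F_p\|_{C^2}<\eta_0$.
\end{enumerate}
For the disk, $W$ may be an arbitrarily large ball.
\end{proposition}

The shears enter in Proposition~\ref{prop:realize}. We follow a very thin band
of energy levels around a loop. After the width of the band is rescaled to one,
a small periodic forcing acts as a vertical shear, and the passage near a
degenerate fixed point acts as a linear shear $T_a$. Degree raising shows that
these two operations approximate any model.

Approximation is not enough, since the boundary circles must be exactly
invariant. An analytic correction can remove an error only if the error is small
on a complex strip, whose width is inversely proportional to the speed of the
flow. A better approximation needs more fixed points, and more fixed points slow
an analytic flow down. We avoid this circularity by building the loop from two
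different analytic curves. All the shears are produced on a slow arc. The
correction is made on a segment where the speed does not depend on their number.

Section~\ref{sec:model} proves Proposition~\ref{prop:model}, and
Section~\ref{sec:ladder} approximates models by words in shears.
Section~\ref{sec:loop} constructs the loop, and Section~\ref{sec:return} its
return map. Section~\ref{sec:newton} carries out the correction and proves
Proposition~\ref{prop:realize} and Theorem~\ref{thm:main}. Earlier work, and the
sources of the techniques we borrow, are discussed in Section~\ref{sec:related}.

\section{A robust model on the annulus}\label{sec:model}

We combine Katok's slow-down \cite{Kat} with the blow-up used in \cite{BT1}. The
hyperbolicity at the boundary must be allowed to be arbitrarily weak.

\begin{lemma}\label{lem:robust}
For every small $\kappa>0$ there are a smooth area-preserving diffeomorphism
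$F_*$ of $\A$ and interior points $q_1,q_2$ such that:
\begin{enumerate}[label=\textup{(\roman*)}]
\item near $Y=j$, $j=0,1$, the map $F_*$ is the time-one map of
$\kappa(Y-j)\sin2\pi s$;
\item $F_*$ has the $1$-jet of the identity at $q_1$ and $q_2$;
\item every smooth area-preserving diffeomorphism $F$ of $\A$ that has these
$1$-jets and is sufficiently $C^2$-close to $F_*$ has a positive Lyapunov
exponent almost everywhere.
\end{enumerate}
\end{lemma}

\begin{proof}
The matrix $\left(\begin{smallmatrix}5&2\\2&1\end{smallmatrix}\right)$ acts on
$\R^2/\sqrt2\,\Z^2$ and fixes the four fixed points of $-\id$. In orthonormal
eigencoordinates $u+\ii v=re^{\ii\phi}$ centered at any of them, it is the
time-one map of $\lambda uv$, where $e^\lambda=3+2\sqrt2$. Replace this
Hamiltonian by
$$
  K=\chi(r)\,uv,
$$
with $\chi=\lambda$ outside a very small disk. Near two of the four points take
$\chi=\pi\kappa$. Near the other two, which will become $q_1,q_2$, take $\chi$
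to be a positive multiple of $r$. Choose $\chi$ so that
$\nu=d\log\chi/d\log r$ lies in $[0,1]$ and $\dot\nu=d\nu/d\log r$ is small. Then
\begin{align*}
  2K_{uv}&=\chi\bigl(2+2\nu+\tfrac12\nu(\nu-2)\sin^22\phi+O(\dot\nu)\bigr),\\
  \Delta K&=\chi\bigl(\tfrac12\nu(\nu+4)\sin2\phi+O(\dot\nu)\bigr),
\end{align*}
so that $2K_{uv}-|\Delta K|\ge\chi(2-\nu-O(|\dot\nu|))\ge\chi/2$. The Lie
derivative of $\calQ=du^2-dv^2$ along $(K_v,-K_u)$ is
$$
  2K_{uv}(du^2+dv^2)+2\Delta K\,du\,dv\ge\tfrac12\chi\,(du^2+dv^2).
$$
The second derivatives of $K$ are bounded. Integrating along the flow, we find
that the modified map satisfies, away from the four points,
\begin{equation}\label{eq:gap}
  F_*^*\calQ-\calQ\ge c\,\mathsf d\,(du^2+dv^2),
\end{equation}
where $c>0$ and $\mathsf d$ is the distance to $\{q_1,q_2\}$.

Pass to the quotient by $-\id$. At $q_1,q_2$ use the area-preserving coordinate
$w=2^{-1/2}re^{2\ii\phi}$. In it, $K$ is a multiple of the cubic $|w|^2\Im w$.
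At the other two points add boundary circles, using the coordinates
$s=\frac12-\phi/\pi$ and $Y=\pi r^2/2$. In these, $K=\kappa Y\sin2\pi s$. We
obtain a smooth annulus of area one. By Moser's theorem \cite{Mos} it can be
identified with $\A$ by an area-preserving map that is given by $(s,Y)$ near one
boundary circle and by $(-s,1-Y)$ near the other. This gives (i) and (ii).

For (iii), write $F=F_*\circ E$ and $\eta=\|E-\id\|_{C^2}$. We claim that
\begin{equation}\label{eq:pert}
  |E^*\calQ-\calQ|\le C\eta\,\mathsf d\,(du^2+dv^2).
\end{equation}
Near $q_i$ the coefficients of $\calQ$ are homogeneous of degree zero in $w$,
while $|E(w)-w|\le C\eta|w|^2$ and $|DE-I|\le C\eta|w|$. This gives
\eqref{eq:pert} there. Near $Y=0$ we have $E=(s+e_1,Y(1+e_2))$ with
$\|e_i\|_{C^1}\le C\eta$. Hence $E^*$ changes the coframe
$(Y^{1/2}ds,\,Y^{-1/2}dY)$ by a matrix $I+O(\eta)$. In this coframe the flat
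metric has constant coefficients, and those of $\calQ$ are smooth functions of
$s$. This gives \eqref{eq:pert} near $Y=0$, and likewise near $Y=1$. On the
remaining compact set it is immediate.

The same computations show that $E$ distorts $\mathsf d$ and the flat metric by
bounded factors. So \eqref{eq:gap} and \eqref{eq:pert} give $F^*\calQ>\calQ$
almost everywhere when $\eta$ is small, and the cone field $\{\calQ\ge0\}$ is
strictly invariant. By Wojtkowski's theorem \cite{Woj}, an area-preserving
diffeomorphism of a compact surface with a measurable cone field that is
strictly invariant almost everywhere has a positive exponent almost everywhere.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:model}]
Choose $\kappa$ so small that the complex flow of $\dot s=\kappa\sin2\pi s$
moves points with $|\Im s|\le\sigma+3$ by less than $1$ in unit time. Let $Q_*$
be a smooth function on $\A$ equal to $\kappa(Y-j)\sin2\pi s$ near $Y=j$. Then
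$F_*=\varphi^1_{Q_*}\circ h$, where $h$ is the identity near $\partial\A$.

Up to a twist $(s+\omega(Y),Y)$, with $\omega$ an integer near each boundary
circle, $h$ is isotopic to the identity through diffeomorphisms supported in the
interior. By Moser's argument the isotopy may be taken area-preserving. Thus $h$
is generated by a time-dependent Hamiltonian that is an affine function of $Y$
near each boundary circle. Freezing it on short time intervals approximates $h$
in $C^2$ by a finite product of autonomous flows of the same kind.

Each of these Hamiltonians, and also $Q_*$, is an element of $\calP$ plus
$Y^2(1-Y)^2$ times a smooth function. Approximate that function in $C^3$ by an
element of $\calP$. This does not change the vector field on $Y=0,1$. Hence
$F_*$ is a $C^2$ limit of $\sigma$-models $F^0$ with no parameter.

Choose $Q_1,\ldots,Q_{10}\in Y^2(1-Y)^2\calP$ whose $2$-jets at $q_1,q_2$,
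modulo constants at each point, form a basis. Put
$E_p=\varphi_{Q_{10}}^{p_{10}}\circ\cdots\circ\varphi_{Q_1}^{p_1}$. This map
fixes $\ell_0$ and $\ell_1$ pointwise. The $1$-jets of $F_*\circ E_p$ at
$q_1,q_2$ define a local diffeomorphism from $\R^{10}$ to
$(\R^2\times SL_2(\R))^2$. Restrict $p$ to a small closed ball. By Brouwer's
theorem, every continuous area-preserving family close enough to $F_*\circ E_p$
has a member to which Lemma~\ref{lem:robust}(iii) applies. Take
$F_p=F^0\circ E_p$ with $F^0$ close to $F_*$.
\end{proof}

\section{Shears and degree raising}\label{sec:ladder}

For a real trigonometric polynomial $\psi$ of mean zero, let
$V_\psi(s,Y)=(s,Y-\psi'(s))$. A \emph{word} is a map
\begin{equation}\label{eq:word}
  V_{\psi_{k+1}}\circ T_{a_k}\circ V_{\psi_k}\circ\cdots\circ
  T_{a_1}\circ V_{\psi_1},
  \qquad a_i\in\R\setminus\{0\}.
\end{equation}
In a \emph{family of words}, $k$ and the $a_i$ are fixed, and the $\psi_i$ have
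bounded degree and depend continuously on the parameter.

\begin{lemma}\label{lem:ladder}
A $\sigma$-model is a uniform limit of families of words on every compact subset
of $\C^2$ on which its defining trajectories exist for all $p$.
\end{lemma}

\begin{proof}
Let $\calL$ be the set of real entire functions $Q$, $1$-periodic in $s$, such
that $(t,z)\mapsto\varphi_Q^t(z)$ is a limit of families of words with parameter
$t$, uniformly on compact subsets of its domain in $\R\times\C^2$. It suffices
to show that $\calP\subset\calL$.

The set $\calL$ contains the trigonometric polynomials in $s$. It is closed
under real multiples, under locally uniform limits, and under
$Q\mapsto Q\circ T_a$. It is also closed under sums and Poisson brackets. To see
this, use the products
$$
  \bigl(\varphi_Q^{t/n}\circ\varphi_{Q'}^{t/n}\bigr)^n,
  \qquad
  \bigl(\varphi_{Q'}^{-1/\sqrt n}\circ\varphi_Q^{-t/\sqrt n}\circ
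  \varphi_{Q'}^{1/\sqrt n}\circ\varphi_Q^{t/\sqrt n}\bigr)^n .
$$
On a compact neighborhood of the limiting trajectories the one-step errors are
$O(n^{-2})$ and $O(n^{-3/2})$. By Gronwall's inequality the products stay in that
neighborhood and converge. Once $n$ is fixed, each factor can be replaced by a
family of words.

It follows that $\calL$ is invariant under
$$
  Q\longmapsto\lim_{a\to0}\frac{Q\circ T_a-Q}{a}=Y\,\partial_sQ .
$$
This is the degree-raising operator of \cite{DeT}. It sends $Y^le^{2\pi\ii ms}$
to $2\pi\ii m\,Y^{l+1}e^{2\pi\ii ms}$, so $\calL$ contains all the spanning
functions of $\calP$ with $m\ne0$. The bracket of $Y^{l+1}e^{2\pi\ii s}$ with
$e^{-2\pi\ii s}$ is a nonzero multiple of $Y^l$, which supplies the rest.
\end{proof}

\section{A loop with stopping points}\label{sec:loop}

Choose analytic functions $x,y$ on $M$ that are positively oriented coordinates
on an open disk containing the square $[-2,2]^2$. If $M$ is closed, put $B=1$.
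If $M$ is the disk, rescale it to have radius $3$, use the standard coordinates,
and put $B=9-x^2-y^2$. Every Hamiltonian on $M$ below is divisible by $B$. Set
$$
  \Gamma=B\,(1-x^2-y),
  \qquad
  H=\eps\,y\,\Gamma\,\bigl(\Gamma^2+y^2P(x)^2\bigr),
$$
where $P$ is a real polynomial of degree $k$ with $k$ simple zeros in $(-1,1)$.

Our loop consists of the segment $\{y=0,\ |x|\le1\}$ and the arc
$\{y=1-x^2,\ |x|\le1\}$. The critical points of $H$ on it are the corner
$o_0=(1,0)$, the \emph{stopping points} $o_1,\ldots,o_k$ above the zeros of $P$,
and the corner $o_{k+1}=(-1,0)$. They are listed in the order of the flow. They
divide the loop into orbits $z_0(t),\ldots,z_{k+1}(t)$, where $z_i$ ends at
$o_i$. Indices are taken modulo $k+2$.

\subsection*{The segment}

On $y=0$ the Hamiltonian field is $X_H=\eps\Gamma^3X_y$, which does not depend on
$P$. Thus $z_0(t)=(\xi(\eps t),0)$, where $\xi(0)=0$, $\xi'=V(\xi)$, and $V$ is
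$(1-x^2)^3$ times an analytic function that is positive on $[-1,1]$. We write
$\langle u\rangle=1+|u|$.

\begin{lemma}\label{lem:segment}
There are $0<w_0<w_1$ and a compact complex neighborhood $W$ of $M$, invariant
under conjugation, with the following properties. The function $\xi$ is
holomorphic near the strip $|\Im u|\le w_1$, and
$1-\xi^2=O(\langle u\rangle^{-1/2})$ there. Each value $\xi(\ii w)$,
$w_0\le w\le w_1$, is taken only once in the strip and lies outside $x(W)$. For
the disk, $W$ may be an arbitrarily large ball.
\end{lemma}

\begin{proof}
For small $w_1$, the flow of $V$ exists on $[-1,1]$ for complex times of modulus
at most $2w_1$ and moves points by $O(w_1)$. The triple zeros of $V$ give the
decay. If $\xi(u)=\xi(\ii w)$, then $\xi(\Re u)=O(w_1)$, so $u=O(w_1)$, and
$u=\ii w$ by local injectivity. Take $w_0=w_1/2$. The values in question are not
real, so any thin enough $W$ will do. We take $w_1$ and $W$ small enough that
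$x$, $y$ and the area form are holomorphic at all points involved.

For the disk, $V=(9-x^2)^3(1-x^2)^3$. The primitive $U(x)=\int_0^xdx/V$ is
holomorphic in the upper half-plane, where it tends at infinity to
$\ii w_\infty$, with $w_\infty=\int_0^\infty dw/V(\ii w)$. The solution $\xi$
maps $\ii(0,w_\infty)$ onto the positive imaginary axis. The real-time orbit of
$\xi(\ii w)$ stays in the upper half-plane and satisfies $U(\xi(u))=u$. Since
$\Im U=w$ along it, it is bounded, uniformly for $w$ bounded away from
$w_\infty$. Hence $\xi$ is holomorphic and injective on $|\Im u|<w_\infty$, and
bounded on narrower strips. By Vitali's theorem it tends uniformly to $\pm1$ at
the ends of those strips, and the decay follows as before. Now take $w_0$ close
to $w_\infty$.
\end{proof}

From now on $\sigma=w_0/\eps$ and $20\eps<w_1-w_0$.

\subsection*{Passing the stopping points}

The next lemma gives time--energy coordinates on a band of energy levels of
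width of order $\delta$, and shows that a stopping point can produce any linear
shear.

\begin{lemma}\label{lem:charts}
Let $a_1,\ldots,a_k$ be nonzero real numbers, put $a_0=a_{k+1}=0$, and let $R>0$.
Put $R_0=\sigma+10$ and $R_i=R$ for $1\le i\le k+1$. We can choose $P$ with
$|P|\le1$ on $W$, the time origins of $z_1,\ldots,z_{k+1}$, a sequence
$\delta\to0$, real Hamiltonians $H_\delta\to H$ on $W$, and integers
$n_i\to\infty$, so that the following holds. For every $R'$ and all small
$\delta$ there are real holomorphic maps $\Phi_i$ on
$$
  \calD_i=\bigl\{-\tfrac12n_{i-1}-R'\le\Re t\le\tfrac12n_i+R',\
  |\Im t|\le R_i,\ |Y|\le R'\bigr\}
$$
such that:
\begin{enumerate}[label=\textup{(\roman*)}]
\item $H_\delta\circ\Phi_i=\delta Y$ and $\partial_t\Phi_i=X_{H_\delta}$, so that
the area form pulls back to $\delta\,dt\wedge dY$;
\item on the overlap, $\Phi_i(t,Y)=\Phi_{i+1}(t-\Theta_i(Y),Y)$, where
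$\Theta_i(Y)=n_i-a_iY+o(1)$;
\item $\Phi_i(t,Y)\to z_i(t)$ locally uniformly, and $\Phi_i(t,Y)$ is within
$C\langle t\rangle^{-1/2}$ of $\{o_0,\ldots,o_{k+1}\}$, with $C$ independent of
$\delta$;
\item $\Phi_1,\ldots,\Phi_{k+1}$ take their values in $W$.
\end{enumerate}
\end{lemma}

\begin{proof}
On the arc, $X_H=\eps y^3P^2X_\Gamma$. After multiplying $P$ by a small constant,
the orbits $z_1,\ldots,z_{k+1}$ extend to $|\Im t|\le R+1$ with values in a
compact subset of the interior of $W$. Put
$$
  H_\delta=H-\sum_ih_i\phi_i,\qquad
  h_0=h_{k+1}=\delta^{1/2},\qquad
  h_i=\lambda_i\delta^{3/4}\quad(1\le i\le k).
$$
Here $\phi_i$ is $B$ times a polynomial in $x,y$, with the $10$-jet of $1$ at
$o_i$ and the $10$-jet of $0$ at the other $o_j$. The numbers $\lambda_i\ne0$ are
chosen below.

At a stopping point $o_i$ the leading homogeneous part of $H$ has degree $d=3$.
Up to a positive factor it is $\Gamma(\Gamma^2+c(x-x(o_i))^2)$ with $c>0$. At a
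corner it has degree $d=4$ and the form $y\Gamma(\Gamma^2+cy^2)$. Neither form
has a real critical point other than the origin. So if $r$ is the distance to
$o_i$, then $|\nabla H_\delta|\asymp r^{d-1}$ near $o_i$, uniformly in $\delta$.

On each small dyadic annulus about $o_i$, the rescaled function $H_\delta+h_i$ is
$C^2$-close to this form. A nonzero level of the cubic is a single arc, and so
is a positive level of the quartic in the quadrant $y,\Gamma>0$. Hence
$\{H_\delta=0\}$ contains a closed orbit $z^\delta$ that converges to the loop.
Near $o_i$ it moves inward to a distance comparable to $|h_i|^{1/d}$ and then
outward, spending time $O(r^{2-d})$ in the dyadic annulus of radius $r$. Mark a
point of $z^\delta$ near each $z_i(0)$, continuously in $\delta$. If $t$ is the
time to the nearest marked point, then
\begin{equation}\label{eq:decay}
  r\le C\langle t\rangle^{-1/2}.
\end{equation}

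Let $Z=\nabla H_\delta/(\nabla H_\delta\cdot\nabla H_\delta)$, computed
bilinearly in the coordinates $x,y$. On the complex ball of radius $cr$ about a
point of $z^\delta$, this field is holomorphic, with $Z=O(r^{1-d})$ and
$\diver Z=O(r^{-d})$. There $X_{H_\delta}=O(r^{d-1})$. Therefore
$$
  \Xi(t,h)=\exp(hZ)\bigl(z^\delta(t)\bigr)
$$
is holomorphic, and stays in that ball, for $|h|\le c'r^d$ and for complex time
increments up to $c'r^{2-d}$. Within bounded time of the $i$th marked point it is
holomorphic for $|\Im t|<R_i+1$ and small $h$, by convergence to $z_i$. We have
$H_\delta\circ\Xi=h$, and Liouville's formula gives
$$
  \partial_t\Xi=J\,X_{H_\delta},\qquad J=1+O(|h|r^{-d}).
$$

Let $\vartheta_i(h)=\int J\,dt$, taken from the $i$th marked point to the next.
This is the passage time on the level $h$. It is holomorphic for $|h|\le c''|h_i|$
and is $O(|h_i|^{(2-d)/d})$. For $h=\delta Y$ and $|Y|\le R'$ we have $J=1+o(1)$,
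and summing over the annuli gives
\begin{equation}\label{eq:drift}
  \int|J-1|\,dt=O\bigl(\delta|h_i|^{(2-2d)/d}\bigr).
\end{equation}
The right side is $O(\delta^{1/4})$ at a corner and $O(1)$ at a stopping point.

At a stopping point, rescaling by $|h_i|^{1/3}$ and dominated convergence give
$$
  |h_i|^{1/3}\vartheta_i(h_i\zeta)\longrightarrow c_i(1+\zeta)^{-1/3}
$$
for small real $\zeta$. Here $c_i\in(0,\infty)$ is the total time along the level
$\pm1$ of the cubic. By Vitali's theorem the same holds for small complex
$\zeta$. Hence
$$
  \vartheta_i(\delta Y)-\vartheta_i(0)\longrightarrow
  -\tfrac13c_i\operatorname{sgn}(\lambda_i)|\lambda_i|^{-4/3}\,Y ,
$$
and we choose $\lambda_i$ to make the limit $-a_iY$.

Define $\Phi_i$ by reparametrizing $\Xi(\cdot,\delta Y)$ by the true time
$\int J\,dt$, measured from the $i$th marked point. The change of parameter has
derivative $1+o(1)$. It is bounded by \eqref{eq:drift}, and it is $o(1)$ within
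bounded time of the marked point. Farther away $r$ is small, so $\Xi$ allows the
bounded complex shift that is needed. This gives (i) and (iv), and with
\eqref{eq:decay} it gives (iii).

Finally, the period $\sum_i\vartheta_i(0)$ is continuous in $\delta$ and tends to
infinity. Choose a sequence on which it is an integer and each $\vartheta_i(0)$
converges modulo $1$. Shifting the time origins for $1\le i\le k+1$ by constants
gives (ii).
\end{proof}

For a function $g$ on $\calD_i$, possibly time-dependent, put
$$
  \|g\|_1=\sum_{l\in\Z}\sup\{|g|:l\le\Re t\le l+1\}.
$$
Let $\phi$ be holomorphic near the closure of $z_i(\{|\Im t|\le R_i\})$ and
vanish to order four at its ends. By (iii) and dominated convergence,
\begin{equation}\label{eq:L1}
  \|\phi\circ\Phi_i-\phi\circ z_i\|_1\longrightarrow0 .
\end{equation}

\section{From words to return maps}\label{sec:return}

Fix $\eps$ and a $\sigma$-model $F_p$. Lift $\A\cup\ell_0\cup\ell_1$ to $\C^2$ and
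take its part with $|\Re s|\le2$. Choose compact neighborhoods
$\calV\Subset\calV'$ of this set on which all the $F_p$ are defined. We may
assume that $\calV'$ and its images lie in a box
$$
  \calB=\{|\Re s|<L,\ |\Im s|<\sigma+5,\ |Y|<2\}.
$$
A constant is \emph{uniform} if it depends only on the data fixed so far.

Given a small $\eta>0$, use Lemma~\ref{lem:ladder} to choose a family of words
\eqref{eq:word} within $\eta$ of $F_p$ on $\calV'$. Choose $R$ so that the images
of $\calV'$ under all its partial products lie in $|\Im s|\le R-2$, and apply
Lemma~\ref{lem:charts}. Uniform constants do not depend on $\eta$, on the word,
on $\delta$, or on $p$. The symbol $o(1)$ refers to $\delta\to0$ with the word
fixed. We denote physical time by $\theta$.

\subsection*{The vertical shears}

There is a real function $b_p(z,\theta)$, $1$-periodic in $\theta$ and continuous
in $p$, such that
\begin{equation}\label{eq:melnikov}
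  \int_\R b_p(z_i(s+\theta),\theta)\,d\theta=\psi_i(s),\qquad1\le i\le k+1 .
\end{equation}
Indeed, take a finite sum of terms $b_*\,q_m(x)e^{2\pi\ii m\theta}$, where
$b_*=By(1-x^2)^4P^4$ and $q_m$ is a polynomial. Such a term contributes
$e^{-2\pi\ii ms}$ times
$$
  \int_\R(b_*q_m)(z_i(t))\,e^{2\pi\ii mt}\,dt .
$$
As $i$ varies, these are integrals of $q_m$ against nonzero, mutually singular,
finite measures on $[-1,1]$. By the Weierstrass theorem they are independent
linear functionals of $q_m$, so they can be prescribed.

The function $b_p$ vanishes on the segment, and to order four at the points
$o_i$. It may be very large, but it will be multiplied by $\delta$. We choose
$R'$ after $b_p$, large enough for all the trajectories below.

\subsection*{The corrections}

For $n\ge0$ put $\sigma_n=\sigma+2^{-n}$ and
$$
  G_n=\frac{\eps\,\xi'(\ii\eps\sigma_n)}{\Gamma(z_0(\ii\sigma_n))^4}\cdot
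  \frac{\Gamma^4}{x-\xi(\ii\eps\sigma_n)} .
$$
By Lemma~\ref{lem:segment}, the $G_n$ are holomorphic and uniformly bounded on
$W$. In $|\Im t|\le R_0$ the only pole of $G_n\circ z_0$ is $\ii\sigma_n$, with
residue $1$. Put $\varrho_n(t)=G_n(z_0(t))-(t-\ii\sigma_n)^{-1}$. Then
$\varrho_n(t)=\eps\hat\varrho(\eps t)$, where
$|\hat\varrho'(u)|\le C\langle u\rangle^{-2}$ independently of $\eps$ and $n$.
Hence
\begin{equation}\label{eq:regular}
  \int_\R|\varrho_n'(s+\theta)|\,d\theta\le C_1\eps
  \qquad(|\Im s|\le R_0),
\end{equation}
where $C_1$ depends only on the choices in Lemma~\ref{lem:segment}.

An \emph{$n$th correction} is a function
$$
  K_n=K_n^++K_n^-,\qquad
  K_n^+=\bigl(\alpha_n(\theta)+\beta_n(\theta)H_\delta/\delta\bigr)G_n,\qquad
  K_n^-(z,\theta)=\overline{K_n^+(\bar z,\theta)},
$$
with $\alpha_n,\beta_n:\R/\Z\to\C$ continuous. Put
$$
  |K_n|=\sup|\alpha_n|+\sup|\beta_n|,\qquad
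  \mu_n=2^{5n}|K_n|,\qquad \mu=\sum_n\mu_n .
$$
Our Hamiltonian will be
\begin{equation}\label{eq:total}
  \calH_p=H_\delta+\delta b_p+\delta\sum_nK_n .
\end{equation}
In the chart $\Phi_i$, with the form $dt\wedge dY$, it becomes
$Y+(b_p+\sum K_n)\circ\Phi_i$.

Complex trajectories in the chart $\Phi_0$ may meet the poles, so we truncate the
fields there. On bounded parts of $\calD_0$ define a holomorphic function
$\tau=t+o(1)$ by $\xi(\eps\tau)=x\circ\Phi_0$. Then
\begin{equation}\label{eq:pole}
  (\tau-\ii\sigma_n)\,G_n\circ\Phi_0\longrightarrow
  (t-\ii\sigma_n)\,G_n\circ z_0
\end{equation}
as holomorphic functions, uniformly in $n$. Call
$\{|\tau\mp\ii\sigma_n|\le2^{-n-5}\}$ the \emph{$n$th disks}. Multiply the vector
field of $K_n$ by a rescaled smooth cutoff, symmetric under conjugation, that is
$1$ outside these disks and $0$ on the disks of half the radius. Real
trajectories are unaffected.

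On $|\Re t|\ge1$, the convergence \eqref{eq:L1} applies to $G_n$, uniformly in
$n$. Together with \eqref{eq:pole} and Cauchy's estimates, this shows that on
$\{|\Im t|\le\sigma+9,\ |Y|\le4\}$ the truncated field and its first three
derivatives have norm $\|\cdot\|_1$ at most $C\mu_n$, with $C$ uniform. Since
$\Gamma$ vanishes on the arc, we also have
\begin{equation}\label{eq:slow}
  \|K_n\circ\Phi_i\|_1=o(1)\,|K_n|,\qquad1\le i\le k+1,
\end{equation}
uniformly in $n$. The same estimate holds within bounded distance of the two ends
of $\calD_0$.

\subsection*{The return map}

We need coordinates in which the time-one map is exactly a translation.

\begin{lemma}\label{lem:fatou}
Let $f$ be holomorphic and symplectic on a fixed neighborhood of a closed box,
and sufficiently close there to $(s,Y)\mapsto(s+1,Y)$. Then there is a
holomorphic symplectic map $\Sigma$ on the box with
$f(\Sigma(s,Y))=\Sigma(s+1,Y)$. It depends holomorphically on $f$, is real when
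$f$ is real, and is the identity when $f$ is the translation.
\end{lemma}

\begin{proof}
The equation $u(s+1)-u(s)=g(s)$ has a bounded linear solution operator on bounded
holomorphic functions on a rectangle. To construct it, take a smooth step
$\chi(\Re s)$ that rises from $0$ to $1$ inside the rectangle, and put
$$
  u_0(s)=\sum_{l\ge1}(\chi g)(s-l)-\sum_{l\ge0}((1-\chi)g)(s+l).
$$
This solves the equation, and $\bar\partial u_0$ is bounded and $1$-periodic.
Subtract its Cauchy transform on the cylinder, and symmetrize the operator under
conjugation.

Write $f=\id+(1,0)+g$. On a slightly larger box, the contraction principle now
solves $u(s+1,Y)-u(s,Y)=g((s,Y)+u(s,Y))$. The map $\id+u$ conjugates the
translation to $f$, so its Jacobian $J$ is $1$-periodic. Compose it with the
inverse of $(s,Y)\mapsto(s,\int_0^YJ\,dY)$.
\end{proof}

In the chart $\Phi_i$, let $\theta$ run from $-\lceil n_{i-1}/2\rceil$ to
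$\lfloor n_i/2\rfloor$ and use the moving coordinate $s=t-\theta$. Let $\calT$ be
the resulting passage through the chart $\Phi_0$. Let $\calS$ be the passage from
its end, through all the other charts, back to its beginning. Together they take
the time $N=\sum n_i$.

At the beginning of $\calD_0$ the time-one map is a translation up to $o(1)$.
Let $\Sigma$ be given there by Lemma~\ref{lem:fatou}, on a box slightly larger
than $\calB$. Define
$$
  F=\Sigma^{-1}\circ\calS\circ\calT\circ\Sigma .
$$
Let $\gamma(s,Y,\theta)\in\calD_0$ be the position at time $\theta$ of the
trajectory whose initial moving coordinates are $\Sigma(s,Y)$. For real $(s,Y)$,
let $\Pi(s,Y)\in M$ be its starting point. By construction, wherever both sides
are defined,
\begin{equation}\label{eq:periodic}
  \gamma(s+1,Y,\theta)=\gamma(s,Y,\theta+1),\qquad F(s+1,Y)=F(s,Y)+(1,0).
\end{equation}
The time-one map $f$ of $\calH_p$ satisfies \eqref{eq:return}. We use
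\eqref{eq:periodic} to extend $\gamma$ and $F$ in $\Re s$.

\begin{lemma}\label{lem:return}
If $\eta+\mu$ is below a uniform threshold and $\delta$ is small, then $F$ is
defined on $\calV$. With a uniform constant $C$:
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\|F-F_p\|_{C^3}\le C(\eta+\mu)$. The same bound holds for
$\gamma-(s+\theta,Y)$, for its first three derivatives in $(s,Y)$, and for its
derivative in $\theta$.
\item If $K_n$ is replaced by $\lambda K_n$, $0\le\lambda\le1$, then
$$
  |\partial_\lambda\gamma|+\|\partial_\lambda F\|_{C^1}\le C\mu_n,
  \qquad
  \|\partial_\lambda^2F\|_{C^1}\le C\mu_n^2 .
$$
The variations of $\calS$ and $\Sigma$ contribute $o(1)|K_n|$ to
$\partial_\lambda F$, uniformly in $n$.
\item $F$ is real. It is holomorphic and symplectic near every point whose
trajectory avoids the disks of the nonzero corrections. On the real circles
$Y=j$, $j=0,1$,
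\begin{equation}\label{eq:exact}
  \oint(Y\circ F)\,d(s\circ F)=j .
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
Consider first $\calS$ without corrections. By \eqref{eq:L1} and Gronwall's
inequality, the motion in the $i$th chart converges to
$$
  \dot s=0,\qquad\dot Y=-\partial_s\,b_p(z_i(s+\theta),\theta).
$$
By \eqref{eq:melnikov}, its total effect is $V_{\psi_i}$. Only $Y$ moves in this
limit, so the size of $b_p$ affects $R'$ and not $R$. By
Lemma~\ref{lem:charts}(ii), the change of chart at $o_i$ converges to $T_{a_i}$.
Thus $\calS$ converges to the word, uniformly on $\calV'$.

Gronwall's inequality also gives $r_0>0$, depending on the word but not on
$\delta$, with the following property. The map $\calS$ remains defined, and
within $2\eta$ of $F_p$, under all holomorphic perturbations of the Hamiltonian
in these charts with $\|\cdot\|_1<r_0$. It depends holomorphically on the
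perturbation. By \eqref{eq:slow} and Cauchy's estimates, its first two
$\lambda$-derivatives are $o(1)|K_n|$ and $o(1)|K_n|^2$. The same holds for
$\Sigma=\id+o(1)$. Since $\calS$ is close to $F_p$ on $\calV'$, its spatial
derivatives near $\calV$ have uniform bounds.

In the chart $\Phi_0$ we have $\|b_p\circ\Phi_0\|_1=o(1)$, and the truncated
corrections have total norm at most $C\mu$ together with three derivatives. The
variational equations give the estimates of (i) and (ii) for this passage. The
chain rule then gives them for $F$.

In (iii) only \eqref{eq:exact} needs proof. Let $c=\Pi([0,1]\times\{j\})$, and let
$e$ be a real path in $\calB$ from $F(0,j)$ to $(0,j)$ whose translate by $(1,0)$
also lies in $\calB$. The curve
$\Lambda=c+f(c)+\cdots+f^{N-1}(c)+\Pi(e)$ is closed and lies in our coordinate
disk. Since $f$ is Hamiltonian, $\Lambda$ and $f(\Lambda)$ enclose the same
signed area. The cycle $f(\Lambda)-\Lambda$ is the image under $\Pi$ of
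$$
  F([0,1]\times\{j\})-[0,1]\times\{j\}+(e+(1,0))-e .
$$
So this cycle encloses zero area, which is \eqref{eq:exact}.
\end{proof}

\section{From approximate to exact invariant circles}\label{sec:newton}

Suppose that $K_0,\ldots,K_{n-1}$ have been chosen, with $\eta+\mu$ small, and
that the later corrections are zero. For $j=0,1$ put
$$
  \gamma_j(s,\theta)=\gamma(s,j,\theta),\qquad\tau_j=\tau\circ\gamma_j .
$$
By Lemma~\ref{lem:return}(i), $\tau_j$ is $C^1$-close to $s+\theta$. Each
trajectory therefore crosses $\Re\tau=0$ once. Let $I_j(s)$ be the value of
$\Im\tau$ at the crossing. This function is $1$-periodic and $C^1$-close to
$\Im s$. For $\sigma\le\varsigma\le\sigma+2$, the set
$$
  S_j^n(\varsigma)=\{s:|I_j(s)|\le\varsigma\}
$$
is a periodic strip bounded by two conjugate, nearly horizontal graphs.

A trajectory that meets the $l$th disks has $|I_j|\ge\sigma_l-2^{-l-4}$. Hence
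$F$ and $\gamma$ are holomorphic in $(s,Y)$ near
$S_j^n(\sigma_n+2^{-n-1})\times\{j\}$.

\subsection*{The linearized equation}

Write $S_j=S_j^n(\sigma_n)$. Trajectories that start in its interior miss the
poles of $K_n$. So we may add $\lambda K_n$ without truncation and differentiate
at $\lambda=0$. Write the result as
$$
  \partial_\lambda F(s,j)=DF(s,j)\,\bigl(U_j^s(s),U_j^Y(s)\bigr).
$$
The function $U_j^Y$ is holomorphic and $1$-periodic. Differentiating
\eqref{eq:exact} shows that its mean is zero.

Let $\mathcal X$ be the real Banach space of pairs $g=(g_0,g_1)$ such that $g_j$
is $1$-periodic, continuous on $S_j$, holomorphic inside, and real on $\R$. It
carries the supremum norm.

\begin{lemma}\label{lem:linear}
Suppose that $C_1\eps<1/32$, that $\eta+\mu$ is below a uniform threshold, and
that $\delta$ is small, independently of $n$. For every $w\in\mathcal X$ there is
a correction $K_n$, linear in $w$, with $|K_n|\le2\|w\|$ and
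$$
  U_j^Y=-w_j',\qquad j=0,1 .
$$
\end{lemma}

\begin{proof}
Define $\zeta_j(\theta)$ by $\tau_j(\zeta_j(\theta),\theta)=\ii\sigma_n$. This
$C^1$ curve runs along the upper boundary of $S_j$ from right to left. It
satisfies $\zeta_j(\theta+1)=\zeta_j(\theta)-1$, and $\zeta_j'$ is close to $-1$.

For fixed $\theta$, the function $K_n^+\circ\Phi_0\circ\gamma_j$ of $s$ has a
simple pole at $\zeta_j(\theta)$, with residue $(\alpha_n+\beta_nY_j)\nu_j$. Here
$Y_j(\theta)$ is the value of $Y$ at the pole, which is close to $j$, and
$\nu_j(\theta)$ is close to $1$ by \eqref{eq:pole}. Both are $1$-periodic. Given
$g\in\mathcal X$, determine $\alpha_n,\beta_n$ by
\begin{equation}\label{eq:residue}
  (\alpha_n+\beta_nY_j)\,\nu_j=-\frac1{2\pi\ii}\,g_j(\zeta_j)\,\zeta_j',
  \qquad j=0,1 .
\end{equation}
Since $Y_1-Y_0$ is close to $1$, this is possible, and $|K_n|\le\|g\|$. We claim
that
\begin{equation}\label{eq:approx}
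  |U_j^Y+g_j'|\le\tfrac18\|g\|\qquad\text{in the interior of }S_j .
\end{equation}

By periodicity we may assume $0\le\Re s\le1$. The flow is holomorphic and
symplectic along the trajectory in question. The variation-of-constants formula
and Lemma~\ref{lem:return}(ii) therefore give
\begin{equation}\label{eq:variation}
  -U_j^Y(s)=\int\partial_s\bigl[K_n(\Phi_0(\gamma_j(s,\theta)),\theta)\bigr]
  \,d\theta+o(1)\|g\|,
\end{equation}
where the integral extends over the passage through $\calD_0$.

Replace $K_n^+$ by its principal part in $s$ and integrate over all
$\theta\in\R$. By \eqref{eq:residue} the result is
$$
  \frac1{2\pi\ii}\int\frac{g_j(\zeta)\,d\zeta}{(\zeta-s)^2}
$$
along the upper boundary of $S_j$. The principal part of $K_n^-$ gives the same
integral along the lower boundary, from left to right. By Cauchy's formula their
sum is $g_j'(s)$. It remains to estimate the difference.

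The range $|\theta|>A$ contributes at most $(C/A+o(1))\|g\|$, both to these
Cauchy integrals and to \eqref{eq:variation}. The constant $C$ is uniform, by
\eqref{eq:L1} and the bound $G_n\circ z_0=O(\langle t\rangle^{-2})$. Fix a uniform
$A$ for which the total is at most $\|g\|/32$.

Now let $|\theta|\le A$. Any $s,\zeta\in S_j$ are joined in $S_j$ by a path of
length at most $2|s-\zeta|$. For a holomorphic function $h$,
\begin{equation}\label{eq:divided}
  \partial_s^l\,\frac{h(s)-h(\zeta)}{s-\zeta}
  =\frac1{(s-\zeta)^{l+1}}\int_\zeta^s(u-\zeta)^l\,h^{(l+1)}(u)\,du .
\end{equation}
Write $K_n^+\circ\Phi_0\circ\gamma_j=\calN(s)/(s-\zeta_j)$. Apply
\eqref{eq:divided} to $h=\tau_j$ with $l\le2$, and use \eqref{eq:pole} and
Lemma~\ref{lem:return}(i). It follows that $\calN$ is within
$C(\eta+\mu+o(1))\|g\|$, in $C^2$, of
$$
  (\alpha_n+j\beta_n)\,(s+\theta-\ii\sigma_n)\,G_n(z_0(s+\theta)).
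$$
Next apply \eqref{eq:divided} to $h=\calN$ with $l=1$. The derivative of the
regular part $(\calN(s)-\calN(\zeta_j))/(s-\zeta_j)$ is then
$(\alpha_n+j\beta_n)\varrho_n'(s+\theta)$, up to an error of the same order. By
\eqref{eq:regular}, the regular parts of $K_n^+$ and $K_n^-$ together contribute
at most
$$
  \bigl(2C_1\eps+C(\eta+\mu)+o(1)\bigr)\|g\| .
$$
This proves \eqref{eq:approx}.

Let $(\calR g)_j$ be the primitive of $-U_j^Y-g_j'$ with mean zero. It is
periodic and extends to a Lipschitz function on $S_j$. Its integral over one
period of either boundary curve is zero, and such a period has length at most
$2$. By \eqref{eq:approx} and the maximum principle,
$\|\calR g\|\le4\cdot\frac18\|g\|$. Take $g=(I+\calR)^{-1}w$.
\end{proof}

\subsection*{The iteration}

\begin{proof}[Proof of Proposition~\ref{prop:realize}]
We take $\eps$ with $C_1\eps<1/32$ and construct the corrections inductively. At
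stage $n$ put
$$
  e_j(s)=Y(F(s,j))-j,\qquad
  E_n=\max_j\ \sup\bigl\{|e_j'(s)|:s\in S_j^n(\sigma_n+2^{-n-1})\bigr\}.
$$
Since $Y\circ F_p=j$ on $\ell_j$, we have $E_0\le C\eta$. All constants in this
proof are uniform.

Let $D_j=\partial_Y(Y\circ F)(\cdot,j)$. For the model, this function is the
reciprocal of $\partial_s(s\circ F_p)$ on $\ell_j$. Hence $1/D_j$ is uniformly
bounded, and $D_j>0$ on $\R$. Choose the real constant $c_j$ so that
$(e_j-c_j)/D_j$ has mean zero. Then $c_j$ is an average of values of $e_j$ on
$\R$, so $|e_j-c_j|\le CE_n$ on $S_j$. Let $w_j$ be the primitive of
$(e_j-c_j)/D_j$ with mean zero, and let $K_n$ be given by
Lemma~\ref{lem:linear}. Thus
$$
  \mu_n\le C2^{5n}E_n .
$$

On $S_j^n(\sigma_n-2^{-n-3})$, truncating $K_n$ does not change the first
variation. There
$$
  e_j+\partial_\lambda e_j\big|_{\lambda=0}
  =e_j+D_jU_j^Y+e_j'U_j^s
  =c_j+e_j'U_j^s .
$$
Cauchy's estimate gives $|e_j''|\le C2^nE_n$ on this strip.
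Lemma~\ref{lem:return}(ii) gives $\|U_j^s\|_{C^1}\le C\mu_n$, and bounds the
Taylor remainder in $\lambda$ by $C\mu_n^2$ in $C^1$. So the derivative of the new
error is at most $C(2^nE_n\mu_n+\mu_n^2)$ on this strip.

The correction changes $I_j$ by at most $C\mu_n$. If $C\mu_n\le2^{-n-3}$, then
$$
  S_j^{n+1}(\sigma_{n+1}+2^{-n-2})
  =S_j^{n+1}(\sigma_n-2^{-n-2})
  \subset S_j^n(\sigma_n-2^{-n-3}),
$$
and we obtain
$$
  E_{n+1}\le C_2\,2^{10n}E_n^2 .
$$
The numbers $\hat E_n=C_22^{10(n+1)}E_n$ satisfy $\hat E_{n+1}\le\hat E_n^2$.
Because the constants do not depend on the word, we may choose $\eta$ so small
that $\hat E_0\le C\eta<1$. By induction,
$$
  \mu_n\le C\eta\,2^{-5n},\qquad\mu\le C\eta .
$$
For small $\eta$, these bounds justify every smallness assumption at the next
stage. One small value of $\delta$ serves for all stages and all $p$.

The series \eqref{eq:total} converges on $W$, since
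$\delta K_n^+=(\delta\alpha_n+\beta_nH_\delta)G_n$. Since $|P|\le1$, the function
$H/\eps$ is bounded on $W$ independently of $\eps$ and of the word. Taking $\eta$,
and then $\delta$, small gives (a).

By Lemma~\ref{lem:return}(ii), the maps $F$ of the successive stages converge to
the map $F$ of $\calH_p$. Since $E_n\to0$, the limiting functions $e_j$ are
constant on $\R$. By \eqref{eq:exact} they vanish. Thus $F$ preserves both boundary
circles. It is within $C\eta$ of $F_p$ in $C^2$, so it restricts to an analytic
area-preserving diffeomorphism $F'_p$ of $\A$, which is a return map.

Each stage depends continuously on $p$: the curves $\zeta_j$ and the equations
\eqref{eq:residue} do, and the Neumann series converges uniformly. The bounds on
$\mu_n$ are uniform in $p$, so the limit is continuous too. This proves (b).
\end{proof}

\subsection*{Proof of the main theorem}

Let $W$ and $w_0$ be given by Proposition~\ref{prop:realize}. For small $\eps$,
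apply Proposition~\ref{prop:model} with $\sigma=w_0/\eps$, and then apply
Proposition~\ref{prop:realize} to the resulting model. For some $p$, the return
map $F'_p$ has a positive Lyapunov exponent almost everywhere. Let $f$ be the
time-one map of $\calH_p$.

By \eqref{eq:return}, each iterate of $F'_p$, reduced to the square $[0,1]^2$,
corresponds under $\Pi$ to a number of iterates of $f$ between $1$ and $2N$. The
derivative of $\Pi$ and its inverse are bounded. Hence $f$ has a positive exponent
almost everywhere on $\Pi([0,1]^2)$, a set of positive area. By Pesin's formula
\cite{Pes}, the metric entropy of an area-preserving $C^2$ surface diffeomorphism
is the integral of its upper exponent. So $f$ has positive metric entropy.

Fix a smaller complex neighborhood $W'$ of $M$, compact in the interior of $W$. By
Cauchy's estimates the field of $\calH_p$ is $O(\eps)$ near $W'$. Thus $f$ is
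holomorphic on $W'$ and within $O(\eps)$ of the identity there. For the disk, $W'$
may be any ball, and $f$ preserves the disk because $\calH_p$ vanishes on its
boundary. Letting $\eps\to0$ gives (a) and (b) of Theorem~\ref{thm:main}. \qed

\section{Related work}\label{sec:related}

Katok \cite{Kat} constructed smooth Bernoulli diffeomorphisms on every surface.
Analytic examples with positive metric entropy are due to Przytycki \cite{Prz},
Gerber \cite{Ger}, Lewowicz and Lima de S\'a \cite{LL}, and Berger \cite{Ber1}.
These constructions do not give maps close to the identity. Our
Lemma~\ref{lem:robust} is a variant of them. Stability under perturbations that
fix finitely many jets goes back to Gerber and Katok \cite{GK}, the use of
quadratic forms goes back to Lewowicz, and stability relative to invariant
boundary circles is taken from \cite{BT1}.

The closest earlier result is that of Berger and Turaev \cite{BT1}, and our overall
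plan is theirs: approximate a relatively robust model by a return map, and then
restore its boundary. Their theorem is stronger in one respect. In the $C^\infty$
topology it applies to every area-preserving map with an elliptic periodic point,
whereas we perturb only the identity. The new ingredients here are the loop with
two speeds and the exact restoration of the boundary on a fixed complex domain.
The recent analytic Anosov--Katok constructions of Berger \cite{Ber2} and
Delaporte \cite{Del} concern elliptic phenomena and do not give positive entropy.

Lemma~\ref{lem:ladder} is the cylindrical form of DeTurck's argument \cite{DeT}.
Berger and Turaev \cite{BT2} had earlier approximated analytic Hamiltonian maps by
vertical shears and nonlinear horizontal shears. What we need from \cite{DeT} is
that the linear horizontal shear is enough, since it is the one our stopping points
produce. Product formulas for holomorphic flows are standard in
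Anders\'en--Lempert theory \cite{For}. The shear created by a degenerate fixed
point was exploited by Kochergin \cite{Koc}. Formulas \eqref{eq:melnikov} and
\eqref{eq:variation} are Poincar\'e--Melnikov integrals; for these, for complex
time--energy coordinates, and for the role of complex singularities, see
\cite{GL}. The iteration is of Kolmogorov's quadratic type, although no small
divisors occur.

\end{document}
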